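\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\eps{\epsilon}

\begin{document}

\title[The order of the minimal volume]{The order of the minimal volume of Calabi-Yau and Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor in the exponent, the smallest volume of an ample Weil divisor on a canonical Calabi-Yau $n$-fold and the smallest anticanonical volume of a terminal Fano $n$-fold. Both are $2^{-\Theta(n2^n)}$. Thus two conjectures of Esser, Totaro, and Wang hold up to a power independent of the dimension. We deduce this from a version of Birkar's birationality theorem with the bound $2^{2^{n+9}}$, in which the order $2^n$ of the exponent is optimal.
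\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a nef and big Weil divisor on a complex projective variety $X$ of dimension $n$. Its \emph{volume}
$$\vol(A)=\lim_{\ell\to\infty}\frac{h^0(X,\ell A)}{\ell^n/n!}=A^n$$
is a positive rational number, which can be very small when $X$ is singular. Birkar proved that if $X$ is $\eps$-lc and $A-K_X$ is pseudo-effective, then $|\ell A|$ defines a birational map for all $\ell$ beyond a bound depending only on $n$ and $\eps$ \cite[Theorem 1.1]{Birkar}. The case $A=-K_X$ is \cite[Theorem 1.2]{Birkarcomp}. In particular, the volume is bounded below. These proofs do not say how the bounds depend on the dimension.

Esser, Totaro, and Wang showed by examples that the birationality bound is at least $2^{c2^n}$ for some $c>0$, both for canonical Calabi-Yau varieties and for terminal Fano varieties \cite{ETW}. We prove an upper bound of the same shape.

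\begin{theorem}\label{main}
Let $0<\eps\leq 1$, and let $X$ be an $\eps$-lc complex projective variety of dimension $n\geq 1$. Let $A$ be a nef and big Weil divisor such that $A+K_X$ and $A-K_X$ are nef. Put $M=2^{2^{n+9}}/\eps^3$.
\begin{enumerate}
\item The linear system $|\ell A|$ is birational for every integer $\ell\geq M$.
\item We have $\vol(A)\geq 1/M^n$.
\end{enumerate}
\end{theorem}

The hypothesis on $K_X$ holds if $X$ is Calabi-Yau (meaning that $K_X\sim_\Q 0$), if $A=-K_X$, or if $A=K_X$. Canonical singularities correspond to $\eps=1$.

The examples of \cite{ETW} come from Sylvester's sequence $s_0=2$, $s_{j+1}=s_0\cdots s_j+1$. With $d=(2s_n-3)(s_n-1)$, a general hypersurface of degree $d$ in
$$\PP(d/s_0,\ldots,d/s_{n-1},s_n-1,s_n-2)$$
is a canonical Calabi-Yau $n$-fold on which $\OO(1)$ has volume
$$V_n=\frac{1}{(2s_n-3)^{n-1}(s_n-1)^{n-1}(s_n-2)}.$$
Appending a weight $1$ gives a terminal Fano $(n+1)$-fold with anticanonical volume $V_n$. Esser, Totaro, and Wang conjectured that these volumes are the smallest possible \cite[Conjectures 3.2 and 3.7]{ETW}. Theorem \ref{main} proves both conjectures up to a fixed power. It also settles, to the same precision, their problem about vanishing spaces of sections on canonical Calabi-Yau varieties.

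\begin{theorem}\label{sharp}
\begin{enumerate}
\item For $n\geq 2$, every ample Weil divisor $A$ on a canonical Calabi-Yau $n$-fold has $\vol(A)\geq 2^{-n2^{n+9}}\geq V_n^{1024}$.
\item For $n\geq 2$, let $m_n$ be the largest value of $\min\{\ell>0:H^0(X,\ell A)\neq 0\}$ among ample Weil divisors $A$ on canonical Calabi-Yau $n$-folds $X$. Then $2^{2^{n-1}}\leq m_n\leq 2^{2^{n+9}}$.
\item For $n\geq 3$, every terminal Fano $n$-fold has $\vol(-K_X)\geq 2^{-n2^{n+9}}\geq V_{n-1}^{2048}$.
\end{enumerate}
\end{theorem}

We have not tried to optimize the powers, and the conjectures in their exact form remain open. Earlier sharp results concern low dimensions or special varieties. J.~Chen and M.~Chen proved the bound $V_2=1/330$ for terminal Fano $3$-folds \cite{CC}. H.~Liu found the largest Fano index of a canonical weighted projective space in every dimension \cite{Liu}. Zhu gave explicit volume and birationality bounds in all dimensions under the assumption that $|A|$ already has image of dimension at least $n-1$ \cite{Zhu}. There has also been progress on the dependence on $\eps$ in fixed dimension, by Bie for lower volume bounds on surfaces \cite{Bie} and by Bie, Du, and Yu for upper bounds on anticanonical volumes \cite{BDY}.

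For varieties with ample canonical class, we show that Theorem \ref{main} has the optimal order in $n$ for each fixed $\eps<1$ (Theorem \ref{gentype}). For $\eps=1$, which is equivalent to the case of smooth varieties of general type, we do not determine the order.

The proof explains why Sylvester's recursion should govern arbitrary varieties. After passing to a $\PP^2$-bundle over $X$, we may assume that there is a rational volume form whose poles are bounded by three times the polarization. Let $e_j$ be the multiple of the polarization needed to create a non-klt locus of dimension at most $j$ at a general point, and let $b_j=(e_0+4)/(e_j+4)$. We show that
\begin{equation}\label{product}
b_k\leq C_k\,b_0b_1\cdots b_{k-1},
\end{equation}
unless $\eps e_0$ is already bounded by the right side. Two features of \eqref{product} give the optimal order: each $b_j$ occurs to the first power, and $C_k=2^{O(k^2)}$ does not depend on $n$. The inequality is modeled on the product-sum inequalities for lattice simplices with one interior point \cite{Hensley,Averkov}, which are proved by Diophantine approximation. Our substitute for that step is Proposition \ref{visible}. It says that the log discrepancy of a volume form, suitably normalized, is minimized by a divisor that is not contracted by a short list of iterated Jacobians. Multiplicities along such a divisor are at most linear in the degree of the variety.

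Several ingredients come from earlier work. We cut down log canonical centers as in Angehrn-Siu \cite{AS}, and estimate their degrees by the successive minima of Ambro-Ito \cite{AI}. The strategy of playing a small divisor against a birational model of bounded degree is Birkar's \cite{Birkarcomp,Birkar}. Minimizers of the log discrepancy of a form are studied in \cite{MN}, and Jacobians are used to detect dependent initial forms in \cite{SU}. Lemma \ref{gauss} is the version for tori of an argument of Griffiths-Harris \cite{GH}.

\section{Preliminaries on Valuations and Log Canonical Centers}

We work over $\C$, and refer to \cite{KM,Laz} for singularities of pairs and multiplier ideals. A normal variety with $\Q$-Cartier canonical class is \emph{$\eps$-lc} if all its log discrepancies are at least $\eps$. Nef divisors are understood to be $\Q$-Cartier. We write $B\preceq B'$ if $B'-B$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. The normalization of a subvariety $F$ is $F^\nu$, and a $\Q$-Cartier divisor keeps its name when pulled back to $F^\nu$.

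Let $K$ be a function field of dimension $k\geq 1$. A \emph{divisorial valuation} on $K$ is $v=c\ord_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a normal model. For a nonzero rational $k$-form $\omega$, put
$$a_\omega(v)=c\,(1+\ord_E\omega).$$
In a finite field extension, divisorial valuations extend and restrict to divisorial valuations, and $a_\omega$ is unchanged, by the Hurwitz formula.

Each $h\in K^*$ has an initial form $\ini(h)$ in the graded ring of $v$, which is $\C(E)[t^{\pm1}]$. So the initial forms generate a field of transcendence degree $k$. The initial forms of a finite extension of $K$ are algebraic over those of $K$. Call $z_1,\ldots,z_r$ \emph{$v$-independent} if their initial forms are algebraically independent over $\C$. Equivalently, the value of every polynomial in the $z_i$ is the least value of its monomials.

Fix $\omega$. For $g=(g_1,\ldots,g_k)$ in $K$, define the \emph{Jacobian}
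$$[g]=[g_1,\ldots,g_k]=dg_1\wedge\cdots\wedge dg_k/\omega\in K.$$
At the generic point of $E$, the fiber of $\Omega^1(\log E)$ embeds in the differentials of $\C(E)(t)$ by $\dlog h\mapsto\dlog\ini(h)$. Hence, for every transcendence basis $g$,
\begin{equation}\label{jac}
a_\omega(v)\geq v\bigl(g_1\cdots g_k/[g]\bigr),\quad\text{with equality if and only if $g$ is $v$-independent.}
\end{equation}
For the same reason, if $g$ is $v$-independent, then the function
\begin{equation}\label{logder}
\frac{\partial\log h}{\partial\log g_i}=\frac{g_i\,[g_1,\ldots,g_{i-1},h,g_{i+1},\ldots,g_k]}{h\,[g]}
\end{equation}
is regular along $E$, and its restriction to $E$ is $\partial\log\ini(h)/\partial\log\ini(g_i)$.

We will move valuations by changing the weights of an independent set.

\begin{lemma}\label{move}
Let $u$ be a divisorial valuation, let $z=(z_1,\ldots,z_k)$ be $u$-independent, and let $\nu\in\Q^k$. For rational $\tau$ near $0$, there are divisorial valuations $u_\tau$ on $K$ with the following properties.
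\begin{enumerate}
\item The tuple $z$ is $u_\tau$-independent, and $u_\tau(z_i)=u(z_i)+\tau\nu_i$.
\item Let $h\in K^*$, and let $P$ be the irreducible polynomial with $P(\ini(h),\ini(z))=0$. If $P$ is homogeneous for weights $(\sigma,\nu)$, then $u_\tau(h)=u(h)+\tau\sigma$ for all sufficiently small $|\tau|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_\tau$ be the monomial valuation on $\C(z)$ with the weights in (1). It is divisorial for small $|\tau|$. If $\phi\in K^*$ has minimal polynomial $X^q+\alpha_1X^{q-1}+\cdots+\alpha_q$ over $\C(z)$, then the least value of $\phi$ among the extensions of $v_\tau$ to $K$ is $\min_i v_\tau(\alpha_i)/i$. This is continuous in $\tau$. Applying this to $\phi$ and $1/\phi$ also shows that all values of $\phi$ stay bounded as $\tau\to0$.

By weak approximation, choose $\phi$ with $u(\phi)<0$ and with positive value at all other extensions of $v_0$. Let $u_\tau$ be an extension of $v_\tau$ minimizing the value of $\phi$. Any cluster point of the $u_\tau$ as $\tau\to 0$, for pointwise convergence on $K^*$, is a valuation that extends $v_0$ and is negative on $\phi$. So it equals $u$. By compactness, $u_\tau\to u$ pointwise.

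For (2), note that $P$ is also homogeneous for the weights given by $u$. The $u$-value of $P(h,z)$ exceeds the common value of its monomials. So for small $|\tau|$, the $u_\tau$-value of $P(h,z)$ exceeds the least $u_\tau$-value of its monomials. Put $\sigma'=u_\tau(h)-u(h)-\tau\sigma$. A monomial $h^jz^\alpha$ of $P$ has $u_\tau$-value equal to $j\sigma'$ plus a constant. If $\sigma'\neq0$, the monomials of least value all have the same $j$. They cannot cancel, because $z$ is $u_\tau$-independent. Therefore $\sigma'=0$.
\end{proof}

\begin{lemma}\label{gauss}
Let $V\subset\mathbb{G}_m^p$ be a closed subvariety of dimension $k$ on which the first $k$ of the coordinates $w_1,\ldots,w_p$ are algebraically independent. Let $H$ be the identity component of the stabilizer of $V$. Let $\gamma$ be the rational map on $V$ given by the functions $\lambda_{ji}=\partial\log w_j/\partial\log w_i$, for $j\leq p$ and $i\leq k$. Near a very general point $y\in V$, the fiber of $\gamma$ through $y$ is contained in $Hy$.
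\end{lemma}

\begin{proof}
Use the local analytic coordinates $x_i=\log w_i$ for $i\leq k$, and put $\phi_j=\log w_j$. Let $q$ be the rank of $\gamma$, and let $\theta_1,\ldots,\theta_q$ be local coordinates on its image. The function $\psi_j=\phi_j-\sum_ix_i\lambda_{ji}$ satisfies $d\psi_j=-\sum_ix_i\,d\lambda_{ji}$. So it is a function of $\theta$, and
$$\sum_i x_i\,\frac{\partial\lambda_{ji}}{\partial\theta_l}=-\frac{\partial\psi_j}{\partial\theta_l}\qquad\text{for all }j,l.$$
On a fiber of $\gamma$, these are linear equations in $x$ with constant coefficients. Their coefficient vectors span the sum of the column spaces of the Hessians of the $\phi_j$. Since Hessians are symmetric, that sum is the annihilator of $\ker d\gamma$, which has dimension $q$. So the fiber is open in an affine subspace in the coordinates $x$. Each $\phi_j=\psi_j+\sum_i x_i\lambda_{ji}$ is affine on it.

It follows that the Zariski closure of the germ of the fiber is a coset $H'y\subset V$ of a subtorus $H'$. For each subtorus $H'\not\subset H$, the points $y$ with $H'y\subset V$ form a proper closed subset of $V$. There are only countably many subtori, so $H'\subset H$ for very general $y$.
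\end{proof}

We turn to log canonical centers. Let $X$ be a klt projective variety of dimension $n$, and let $L$ be a nef and big $\Q$-divisor. For $0\leq j<n$ and $t\in\Q_{>0}$, consider the following condition on a smooth point $x$:
\begin{quote}
there is an effective $\Delta\sim_\Q tL$ such that the non-klt locus of $(X,\Delta)$ contains $x$ and has dimension at most $j$ at $x$.
\end{quote}
Define $e_j=e_j(X,L)$ as the infimum of the $t$ for which this holds at general points, and put $e_n=0$. Then $\infty>e_0\geq\cdots\geq e_n$. For $q$ with $qtL$ Cartier, the pairs $(x,\Delta)$ as above with $q\Delta\in|qtL|$ form a constructible set, by resolution in families. Hence there is a countable union $Z$ of proper closed subsets of $X$ such that, for $x\notin Z$, the condition holds for all $t>e_j$ and fails for all $t<e_j$.

We freely enlarge $Z$ by countably many proper closed subsets. In particular, $Z$ will contain the singular locus and an effective divisor $E_0$ such that $\ell_1L\sim H_0+E_0$, with $\ell_1L$ Cartier and $H_0$ very ample. Then $L$ is big on every subvariety not contained in $Z$.

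\begin{lemma}\label{nadel}
Let $G$ be a Weil divisor on $X$ such that $G-sL$ is nef for some rational $s>2e_0$. Then $|K_X+G|$ is birational.
\end{lemma}

\begin{proof}
Choose a rational $t$ with $e_0<t<s/2$. For $j=0$, some irreducible family of pairs $(x,\Delta)$ as above dominates $X$. Two general members $(x,\Delta)$ and $(x',\Delta')$ have $x\notin\Supp\Delta'$ and $x'\notin\Supp\Delta$. So $x$ and $x'$ are isolated points of the non-klt locus of $\Delta+\Delta'$. Let $\mu\colon W\to X$ be a resolution that is an isomorphism over the smooth locus. Since $G-2tL$ is nef and big, Nadel vanishing applies to $K_W+\lceil\mu^*G\rceil$ and the boundary $\mu^*(\Delta+\Delta')+\lceil\mu^*G\rceil-\mu^*G$. It gives sections separating $x$ and $x'$, which push forward to sections of $K_X+G$.
\end{proof}

Let $L$ be a big $\Q$-Cartier divisor on a projective variety $F$ of dimension $k$, and let $x\in F$ be very general. For $0\leq j<k$, let $\mu_j(F,L)$ be the supremum of the $\mu>0$ such that, for some $\ell$, the sections of $\ell L$ vanishing to order at least $\ell\mu$ at $x$ have a common zero locus of dimension at most $j$ at $x$. These are the successive minima $\eps_{k-j}(L)$ of Ambro and Ito, who proved \cite[Section 3]{AI} that
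\begin{equation}\label{minkowski}
\vol(L)\leq k!\,\mu_0\cdots\mu_{k-1}.
\end{equation}

A subvariety $F$ is an \emph{lc center} of $(X,\Delta)$ if the pair is lc at the generic point of $F$ and $F$ is the center of a divisor of log discrepancy $0$. We also count $X$ as an lc center of $(X,0)$. It matters that the constants in the next lemma depend on $k$ and not on $n$.

\begin{lemma}\label{center}
Let $1\leq k\leq n$, and let $t$ be rational with $e_k<t<e_{k-1}$. There are an effective $\Delta\sim_\Q t'L$ with $0\leq t'\leq t$ and a $k$-dimensional lc center $F\not\subset Z$ of $(X,\Delta)$ with the following properties.
\begin{enumerate}
\item $L^k\cdot F\leq k!\,k^k/\prod_{j<k}(e_j-t)$.
\item Suppose that $\C(F)$ has a transcendence basis $f_1,\ldots,f_k$ with $\dv f_i+B\geq0$ on $F^\nu$, where $0\leq B\preceq sL$. Then $e_0-t\leq ks$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=n$, take $F=X$. Otherwise, at a point outside $Z$, some effective divisor $\Q$-linearly equivalent to $tL$ has non-klt locus of dimension exactly $k$. Let $F$ be a $k$-dimensional component through that point, and scale the divisor by its lc threshold at the generic point of $F$ to get $\Delta$. We claim that
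\begin{equation}\label{minima}
\mu_j(F^\nu,L)\leq k/(e_j-t)\qquad\text{for }0\leq j<k.
\end{equation}
Then (1) follows from \eqref{minkowski}. In (2), powers of the functions $f_i-f_i(x)$ show that $\mu_0\geq1/s$, so (2) follows too.

Let $x\in F$ be very general, and let $0<\mu<\mu_j$. Choose sections of a Cartier multiple $\ell L$ on $F^\nu$ as in the definition of $\mu_j$. Let $H$ be a large multiple of $H_0$. We may assume that the conductor ideal of $F$, twisted by $H$, has a section not vanishing at $x$. By Fujita's vanishing theorem, we may also assume that $I_F\otimes\OO_X(p\ell L+H)$ is globally generated and has $H^1=0$ for all $p\geq0$.

The $p$th powers of the chosen sections, multiplied by the conductor section, descend to $F$ and lift to $X$. Add all sections of $p\ell L+H$ vanishing on $F$, and then multiply everything by a power of the equation of $E_0$. We get a linear system in $|(p\ell+\ell_0)L|$, with $\ell_0$ independent of $p$. Its base ideal $\mathfrak b$ is contained in $\mathfrak m_x^{\lceil p\ell\mu\rceil}+I_F$, and its base locus has dimension at most $j$ at $x$.

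There is a divisorial valuation $v$ centered at $x$ with $v(\mathfrak b)\geq p\ell\mu$ and with log discrepancy $k$ for $(X,\Delta)$. If $F=X$, take $\ord_x$. Otherwise, let $E$ be a divisor of log discrepancy $0$ with center $F$ on a log resolution. At a general point of $E$ over $x$, the map $E\to F$ is smooth and no other boundary component passes. Take the monomial valuation giving a large weight to the equation of $E$ and weight $1$ to lifts of $k$ local coordinates of $F$ at $x$.

Let $\beta>k/(p\ell\mu)$ be rational, and let $\Xi$ be the average of many general members of the linear system. For small rational $\eta>0$, the pair $(X,(1-\eta)\Delta+\beta\Xi)$ is not klt at $x$, as $v$ shows. Near $x$ it is klt outside the base locus, by Bertini's theorem. Since $x\notin Z$, we get $e_j\leq t+\beta(p\ell+\ell_0)$. Letting $\beta$ decrease to $k/(p\ell\mu)$ and $p\to\infty$ gives $e_j\leq t+k/\mu$. This proves \eqref{minima}.
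\end{proof}

The last two lemmas put a volume form on such a center, and bound first its poles and then its zeros. In both, $Y$ is an $\eps$-lc projective variety, $0<\eps\leq1$, and $\Gamma$ is an effective Weil divisor with $K_Y+\Gamma\sim0$.

\begin{lemma}\label{form}
There is a countable union $Z$ of proper closed subsets of $Y$, containing $\Supp\Gamma$, such that every subvariety $F\not\subset Z$ of dimension $k\geq1$ has a nonzero rational $k$-form $\omega$ with
\begin{equation}\label{poles}
a_\omega(\ord_P)+\ord_P\Gamma\geq\eps\qquad\text{for every prime divisor $P$ over $F$.}
\end{equation}
\end{lemma}

\begin{proof}
The subvarieties of $Y$ form countably many families. By Noetherian induction, it suffices to treat a general member of a family $U\subset Y\times B$ with $B$ smooth and irreducible and with $U$ dominating $Y$. Choose functions $t_1,\ldots,t_q$ on $B$ that form a transcendence basis of $\C(U)$ over $\C(Y)$. After shrinking $B$, they define a dominant generically finite morphism $U\to Y\times\mathbb A^q$.

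Let $\Omega$ be a top form on $Y$ with divisor $-\Gamma$, and put $\Omega'=\Omega\wedge dt_1\wedge\cdots\wedge dt_q$. Since $Y\times\mathbb A^q$ is $\eps$-lc, the Hurwitz formula gives $a_{\Omega'}(\ord_P)+\ord_P\Gamma\geq\eps$ for every prime divisor $P$ over $U$. So on a log resolution $U'$ of $U$, the divisor $\dv\Omega'+\Gamma$ has simple normal crossing support and coefficients at least $\eps-1$.

Shrink $B$ so that $U'$ and all strata are smooth over $B$, the fibers of $U'$ resolve those of $U$, and $K_B$ is trivial. Dividing $\Omega'$ by a generator of $K_B$ gives a form $\omega$ on each fiber. Again $\dv\omega+\Gamma$ has simple normal crossing support and coefficients at least $\eps-1$. This implies \eqref{poles}.
\end{proof}

We use subadjunction in the form of \cite[Theorem 1.2]{FH}. If $X$ is normal and projective, $\Delta\geq0$, $K_X+\Delta$ is $\Q$-Cartier, and $F$ is an lc center, then $(K_X+\Delta)|_{F^\nu}-K_{F^\nu}$ is $\Q$-linearly equivalent to an effective divisor plus the pushforward of a nef divisor from a birational model. In particular, $K_{F^\nu}\preceq K_X+\Delta+H$ for every big $\Q$-Cartier divisor $H$ on $F^\nu$. We need a refinement, because $\Gamma$ may have very small coefficients on $F^\nu$.

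\begin{lemma}\label{adjunction}
Let $\Delta\geq0$ be $\Q$-Cartier, and let $F$ be an lc center of $(Y,\Delta)$ not contained in $\Supp\Gamma\cup\operatorname{Sing}Y$. Let $\Sigma$ be the reduced support of $\Gamma$ on $F^\nu$. Then $K_{F^\nu}+\Sigma\preceq\Delta+H$ for every big $\Q$-Cartier divisor $H$ on $F^\nu$.
\end{lemma}

\begin{proof}
The case $F=Y$ is clear. Otherwise, choose a Cartier divisor $G$ and an integer $r\geq2$ such that $r(G+\Gamma)$ is very ample, and let $R$ be a general member of $|r(G+\Gamma)|$. Let $\pi\colon Y'\to Y$ be the associated normal cyclic cover of degree $r$. Then
$$K_{Y'}=\pi^*\bigl(K_Y+(1-1/r)R\bigr),\qquad \pi^*(G+\Gamma)\sim(\pi^*R)_{\rm red}.$$
So $\pi^*\Gamma$ is Cartier away from $\pi^{-1}(R)$. The cover is \'etale over the generic point of $F$, so each component of $\pi^{-1}(F)$ dominating $F$ is an lc center of $(Y',\pi^*\Delta)$. Let $q\colon F'\to F^\nu$ be the map from the normalization of one of them. Subadjunction gives
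$$K_{F'}+q^*\Gamma\preceq q^*\bigl(\Delta+(1-1/r)R+H\bigr).$$

On $F^\nu$, the divisor $R$ is reduced, and none of its components lies over $\Supp\Gamma\cup\operatorname{Sing}Y$. Hence $q$ has ramification index $r$ over $R$. Moreover, $q^*\Gamma$ has integer coefficients, so $q^*\Gamma\geq(q^*\Sigma)_{\rm red}$. The Hurwitz formula now gives
$$K_{F'}+q^*\Gamma\geq q^*\bigl(K_{F^\nu}+\Sigma+(1-1/r)R\bigr).$$
Combine the two inequalities and push forward by $q$.
\end{proof}

\section{Proof of Main Results}

We first find the divisor promised in the introduction, and use it to prove \eqref{product} when the anticanonical class is effective. We then reduce Theorem \ref{main} to that case and compare the result with the known examples. Throughout this section, $T_k=2^{k+1}(k+1)$.

\subsection{A Divisor of Small Multiplicity}

Let $K$ be a function field of dimension $k\geq1$ with a nonzero $k$-form $\omega$ and a transcendence basis $f=(f_1,\ldots,f_k)$. Let $R_0\subset R_1\subset\cdots$ be $\C$-linear subspaces of $K$ such that $1\in R_0$, each $f_i$ lies in $R_1$, and
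\begin{equation}\label{filtration}
R_iR_j\subset R_{i+j},\qquad [R_{j_1},\ldots,R_{j_k}]\subset R_{j_1+\cdots+j_k+1}.
\end{equation}
Put $S_1=\{f_1,\ldots,f_k,[f]\}$, and define $\|v\|=\max_{h\in S_1}|v(h)|$.

\begin{proposition}\label{visible}
There is a prime divisor $E$ on a model of $K$ such that $u=\ord_E$ has $\|u\|>0$ and satisfies the following.
\begin{enumerate}
\item Every divisorial valuation $v$ has $a_\omega(v)\geq\rho\|v\|$, where $\rho=a_\omega(u)/\|u\|$.
\item There are $k-1$ functions, each a quotient of two elements of $R_{T_k}$, that are regular along $E$ and have algebraically independent restrictions to $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider expressions formed from the $f_i$ by iterating Jacobians. Give each $f_i$ weight $1$, and give a Jacobian the sum of the weights of its entries plus $1$. An expression of weight $j$ lies in $R_j$. Let $\cS$ be the finite set of nonzero functions given by expressions of weight at most $T_k/2$.

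\emph{Step 1: the choice of $E$.} Take a smooth projective model on which $\omega$ and all $h\in\cS$ have divisors supported in a simple normal crossing divisor $\sum E_i$. We also require that the fractional ideal generated by the $h^{\pm1}$, for $h\in S_1$, be invertible. Put $u_i=\ord_{E_i}$. For every divisorial valuation $v$ and every $h\in\cS$,
$$v(h)=\sum_i v(E_i)u_i(h),\qquad \|v\|=\sum_i v(E_i)\|u_i\|,\qquad a_\omega(v)\geq\sum_i v(E_i)a_\omega(u_i).$$
If $\|u_i\|=0$, then $f$ is not $u_i$-independent, since otherwise $u_i$ would be trivial on $\C(f)$ and hence on $K$. In that case $a_\omega(u_i)>0$ by \eqref{jac}. Let $\rho$ be the minimum of $a_\omega(u_i)/\|u_i\|$ over the remaining indices. Then $a_\omega(v)\geq\rho\|v\|$ for all $v$.

Call $v$ a \emph{minimizer} if $\|v\|>0$ and equality holds, and put $\mathbf p(v)=(v(h)/\|v\|)_{h\in\cS}$. If $v$ is a minimizer, then so is each $u_i$ with $v(E_i)>0$. Hence $\mathbf p(v)$ lies in the convex hull of the points $\mathbf p(u_i)$ with $u_i$ a minimizer. Choose a minimizer $u=\ord_E$ among the $u_i$ such that $\mathbf p(u)$ is a vertex of this polytope. Then (1) holds.

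\emph{Step 2: Jacobians produce new initial forms.} Let $S\supset S_1$ be a finite subset of $K^*$. Choose a maximal $u$-independent subset of $S$, and complete it to a transcendence basis $g$ contained in $S$. We claim that either $g$ is $u$-independent, or $\ini([g])$ is transcendental over the initial forms of $S$.

Suppose that neither holds. Number $g$ so that $g_k$ is outside the maximal independent subset, and put $K_0=\C(g_1,\ldots,g_{k-1})$. Then the initial forms of $S\cup\{[g]\}$ are algebraic over those of $K_0$. The initial forms of $K_0(g_k)$ have transcendence degree $k$, while those of $K_0$ have transcendence degree at most $k-1$. So some polynomial in $K_0[g_k]$ has initial form transcendental over those of $K_0$. Split it over a finite extension $K_1$ of $K_0$, and extend $u$ to the compositum $KK_1$. One of the linear factors $z_k=g_k-c$, with $c\in K_1$, has initial form transcendental over those of $K_1$.

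There is then no cancellation in any sum $\sum\alpha_jz_k^j$ with $\alpha_j\in K_1$. It follows that the initial forms of $K_1$ have transcendence degree exactly $k-1$. Choose $u$-independent elements $z_1,\ldots,z_{k-1}$ of $K_1$. For some $\phi\in K_1^*$,
$$\omega=\frac{\phi\,z_k}{[g]}\,\dlog z_1\wedge\cdots\wedge\dlog z_k.$$
Apply Lemma \ref{move} to $KK_1$ with $\nu=(0,\ldots,0,1)$. The initial forms of $\phi$, of $[g]$, and of the elements of $S$ are algebraic over $\ini(z_1),\ldots,\ini(z_{k-1})$. So their values do not change. Hence $\|u_\tau\|=\|u\|$ and $a_\omega(u_\tau)=a_\omega(u)+\tau$. For $\tau<0$, the restriction of $u_\tau$ to $K$ contradicts (1). This proves the claim.

Now start with $S_1$, which contains an element of nonzero value and hence a $u$-independent element. Given $S_j$, choose $g$ as above. If $g$ is not $u$-independent, put $S_{j+1}=S_j\cup\{[g]\}$. By induction, $S_j$ contains $j$ elements that are $u$-independent, and the weights of its elements add up to at most $2^j(k+1)-1$. The process stops at some $j\leq k$. We obtain a $u$-independent transcendence basis $g$ such that $g_1,\ldots,g_k$ and $[g]$ all lie in $\cS$.

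\emph{Step 3: the divisor $E$ is not contracted.} The initial forms of the elements of $\cS$ define a subvariety $V\subset\mathbb G_m^{\cS}$ of dimension $k$. Let $H$ be the identity component of its stabilizer. It contains the nonzero cocharacter $w=(u(h))_{h\in\cS}$. Among the functions $h^{\pm1}$ with $h\in S_1$, take those of value $\|u\|$, and let $\chi_1,\ldots,\chi_r$ be their pairwise ratios. These have value $0$, and we also view them as characters of $\mathbb G_m^{\cS}$.

We claim that the common kernel of the $\chi_l$ in $H$ has dimension $1$. If not, it contains a cocharacter $\nu=(\nu_h)$ that is not proportional to $w$. Since $\nu$ preserves $V$, the irreducible relation between $\ini(h)$ and $\ini(g)$ is homogeneous for $\nu$, for each $h\in\cS$. Lemma \ref{move} gives valuations $u_\tau$ for which $g$ is independent and
$$u_\tau(h)=u(h)+\tau\nu_h\qquad\text{for all }h\in\cS.$$
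For small $|\tau|$, the function $a_\omega(u_\tau)$ is affine in $\tau$ by \eqref{jac}. So is $\|u_\tau\|$, because $\nu$ is killed by the $\chi_l$. The affine function $a_\omega(u_\tau)-\rho\|u_\tau\|$ is nonnegative and vanishes at $\tau=0$, so it vanishes identically. Thus $u_\tau$ and $u_{-\tau}$ are minimizers. But $\mathbf p(u)$ lies strictly between the distinct points $\mathbf p(u_\tau)$ and $\mathbf p(u_{-\tau})$, contrary to the choice of $u$.

By this claim and Lemma \ref{gauss}, the functions $\partial\log\ini(h)/\partial\log\ini(g_i)$, together with the $\chi_l$, define a rational map on $V$ whose very general fibers have dimension at most $1$. So $k-1$ of these functions are algebraically independent. They are the restrictions to $E$ of functions \eqref{logder} or of functions $\chi_l$. By \eqref{filtration}, each of those is a quotient of two elements of $R_{T_k}$.
\end{proof}

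\begin{corollary}\label{gap}
Let $F$ be a normal projective variety of dimension $k\geq 1$, with a nonzero rational $k$-form $\omega$ and a transcendence basis $f_1,\ldots,f_k$. Let $0\leq\Theta_0\leq\Theta$ be $\Q$-divisors, with $\Theta$ nef, such that
$$\dv f_i+\Theta_0\geq0,\qquad \dv\omega+(\Theta_0)_{\rm red}\leq\Theta_0.$$
Put $N=T_k^{k-1}\Theta^k$. Let $\Gamma$ be an effective $\Q$-Cartier $\Q$-divisor satisfying \eqref{poles}, and suppose that $\Gamma\preceq\delta\Theta$ with $0\leq\delta N<\eps$. Then every prime divisor $P$ over $F$ has
$$|\ord_Pf_i|\leq(k+1)\,N\,a_\omega(\ord_P)\qquad\text{for all }i.$$
\end{corollary}

\begin{proof}
Let $R_j=H^0(F,\lfloor j\Theta_0\rfloor)$. Along a component of $\Theta_0$, the order of $dg_1\wedge\cdots\wedge dg_k$ is at least $\ord(g_1\cdots g_k)-1$. Along any other prime divisor this form is regular if the $g_i$ are. So \eqref{filtration} holds. Take $u=\ord_E$ and functions $\phi_1,\ldots,\phi_{k-1}$ as in Proposition \ref{visible}.

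Pass to a resolution on which $E$ appears and each $\phi_i$ is a morphism to $\PP^1$. The polar divisor $M_i$ of $\phi_i$ is nef, and $M_i\preceq T_k\Theta$. Therefore
$$E\cdot M_1\cdots M_{k-1}\geq1,\qquad \Theta\cdot M_1\cdots M_{k-1}\leq N.$$
Hence $u(B)\leq sN$ for every effective $\Q$-Cartier $\Q$-divisor $B\preceq s\Theta$.

In particular, $u(\Gamma)<\eps$. By \eqref{poles}, $a_\omega(u)$ is positive. It is an integer, so $a_\omega(u)\geq1$. For $h\in S_1$, the divisor of $h$ is the difference of the effective divisors $\dv h+(k+1)\Theta$ and $(k+1)\Theta$. So $\|u\|\leq(k+1)N$. Thus $\rho\geq1/((k+1)N)$, as required.
\end{proof}

\subsection{Sylvester Inequalities}

\begin{proposition}\label{sylvester}
Let $Y$ be an $\eps$-lc projective variety of dimension $d\geq2$, where $0<\eps\leq1$. Let $D$ and $\Gamma$ be effective Weil divisors such that $D$ is nef and big, $K_Y+\Gamma\sim0$, and $D\leq\Gamma\preceq3D$. Then $|mD|$ is birational for some positive integer $m\leq2^{27\cdot2^d}/\eps$.
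\end{proposition}

\begin{proof}
Let $e_j=e_j(Y,D)$ and $m=\lfloor2e_0\rfloor+1$. By Lemma \ref{nadel}, $|mD-\Gamma|$ is birational, and hence so is $|mD|$. It remains to bound $e_0$. Enlarge $Z$ to contain the set in Lemma \ref{form}, the support of an effective divisor $\Q$-linearly equivalent to $3D-\Gamma$, and the complement of a dense open set on which $|mD|$ is an embedding. Put
$$c_j=e_j+4,\qquad b_j=c_0/c_j,\qquad B_k=b_0\cdots b_{k-1},\qquad C_k=3k(k+1)\,T_k^{k-1}\,k!\,(12k)^k.$$
We claim that for each $1\leq k\leq d$,
\begin{equation}\label{dichotomy}
c_0\leq C_kB_k/\eps\qquad\text{or}\qquad b_k\leq C_kB_k.
\end{equation}

If $c_{k-1}\leq2c_k$, then $b_k\leq2b_{k-1}$, and the second inequality holds. So assume that $c_{k-1}>2c_k$. Then $e_{k-1}>e_k+1$. Choose a rational $t$ with $e_k<t<e_k+1$, and let $F$ be the center given by Lemma \ref{center}. For $j<k$ we have $c_j>8$, and
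$$e_j-t>c_j-c_k-1>c_j/2-1>c_j/3.$$
Therefore
\begin{equation}\label{degree}
D^k\cdot F\leq\frac{k!\,(3k)^k}{c_0\cdots c_{k-1}}.
\end{equation}

We now work on $F^\nu$. Choose a form $\omega$ by Lemma \ref{form}. Choose a transcendence basis $f_1,\ldots,f_k$ among the restrictions of the functions in $H^0(Y,mD)$. Let $\Sigma$ be the reduced support of $\Gamma$, and put
$$Q=\dv\omega+\Sigma+\Gamma.$$
Along a component $P$ of $\Sigma$, the coefficient of $Q$ is $a_\omega(\ord_P)+\ord_P\Gamma$. Along any other prime divisor, it is the integer $\ord_P\omega$. By \eqref{poles}, $Q$ is effective. By Lemma \ref{adjunction}, with $H$ a small multiple of $D$, we have $Q\preceq sD$ for every rational $s>t+3$. Fix such an $s<c_k$.

Put $\Theta_0=mD+2Q$. Then $\dv f_i+\Theta_0\geq0$. The description of the coefficients of $Q$ shows that $\dv\omega+(\Theta_0)_{\rm red}\leq\Theta_0$. Choose a rational $\theta$ between $3c_0$ and $4c_0$. Since $m+2s\leq3c_0$, there is a $\Q$-divisor $\Theta\geq\Theta_0$ with $\Theta\sim_\Q\theta D$. We have $\Gamma\preceq\delta\Theta$ with $\delta=3/\theta\leq1/c_0$. By \eqref{degree},
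$$N:=T_k^{k-1}\Theta^k\leq T_k^{k-1}\,k!\,(12k)^kB_k=\frac{C_kB_k}{3k(k+1)}.$$

If $\delta N\geq\eps$, then $c_0\leq N/\eps$, which gives the first inequality in \eqref{dichotomy}. Otherwise Corollary \ref{gap} applies. The poles of the $f_i$ lie in $\Sigma$, where the coefficients of $Q$ are at least $a_\omega$. So
$$\dv f_i+(k+1)NQ\geq0\qquad\text{for all }i.$$
Lemma \ref{center}(2) now gives $c_0/3\leq e_0-t\leq k(k+1)Nc_k$. Thus $b_k\leq3k(k+1)N\leq C_kB_k$. This proves \eqref{dichotomy}.

To solve the recursion, use $k\cdot k!\leq k^k$ and $18k^2(k+1)\leq2^{k+7}$ to get
$$C_k=3k\cdot k!\cdot2^{k^2-1}\bigl(12k(k+1)\bigr)^k\leq2^{k^2}\bigl(18k^2(k+1)\bigr)^k\leq2^{2k^2+7k}.$$
Let $k$ be the first index at which the first inequality in \eqref{dichotomy} holds, or let $k=d$ if there is none. Since $c_0=4b_d$, in both cases $c_0\leq4C_kB_k/\eps$. We have $B_1=1$, and $B_{j+1}\leq C_jB_j^2$ for $1\leq j<k$. Therefore
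$$\log_2(C_kB_k)\leq\sum_{j=1}^k2^{k-j}\log_2C_j\leq2^d\sum_{j\geq1}\frac{2j^2+7j}{2^j}=26\cdot2^d.$$
Finally, $m\leq2c_0\leq8\cdot2^{26\cdot2^d}/\eps\leq2^{27\cdot2^d}/\eps$.
\end{proof}

\subsection{Polarized Varieties}

Neither $A$ nor $-K_X$ need be effective in Theorem \ref{main}. We supply both divisors at the cost of two dimensions, which only multiplies the exponent by $4$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $L_0=0$, $L_1=A$, and $L_2=A-K_X$. Define
$$\pi\colon Y=\Proj_X\bigoplus_{a_0,a_1,a_2\geq0}\OO_X(a_1L_1+a_2L_2)\longrightarrow X,$$
where the grading is by $a_0+a_1+a_2$. Over the smooth locus of $X$, this is a $\PP^2$-bundle. Locally on $X$, there is a finite abelian cover $U\to X$, \'etale in codimension one, on which $L_1$ and $L_2$ become trivial. Then $Y$ is locally a quotient of $U\times\PP^2$ by a finite group acting freely in codimension one.

We check that $Y$ is $\eps$-lc. Let $P$ be a prime divisor over $Y$. If its center dominates $X$, then $Y$ is smooth at the generic point of that center, and the log discrepancy is at least $1$. Otherwise $\ord_P$ restricts on $\C(X)$ to $q\ord_{P'}$, for a prime divisor $P'$ over $X$ and an integer $q\geq1$. Viewed as a homogeneous function of valuations, log discrepancy is preserved by finite covers \'etale in codimension one. It can only decrease under restriction from $U\times\PP^2$ to $U$. So the log discrepancy of $P$ is at least $q\eps$.

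Let $\Sigma_0,\Sigma_1,\Sigma_2$ be the three coordinate divisors of $Y$, and put $D=\Sigma_0$. They are $\Q$-Cartier Weil divisors with no common point, and $D\sim\Sigma_i+\pi^*L_i$. Since the $L_i$ are nef, $D$ is nef. Moreover,
$$K_Y\sim-3D+\pi^*(K_X+L_1+L_2)=-3D+2\pi^*A\sim-D-2\Sigma_1.$$
So $\Gamma=D+2\Sigma_1$ satisfies $K_Y+\Gamma\sim0$ and $D\leq\Gamma\preceq3D$.

Let $V\subset X$ be a subvariety of dimension $k\geq1$ meeting the smooth locus, and let $Y_V$ be the component of $\pi^{-1}(V)$ dominating $V$. The relation $\prod_i(D-\pi^*L_i)=0$ gives
$$D^{k+2}\cdot Y_V=\sum_{j=0}^kA^{k-j}L_2^j\cdot V.$$
The divisors $L_2$ and $2A-L_2=A+K_X$ are nef. Hence
\begin{equation}\label{compare}
A^k\cdot V\leq D^{k+2}\cdot Y_V\leq2^{k+1}A^k\cdot V.
\end{equation}
Taking $V=X$ shows that $D$ is big. By Proposition \ref{sylvester} with $d=n+2$, the system $|mD|$ is birational for some $m\leq2^{108\cdot2^n}/\eps$.

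If $V$ meets a suitable dense open subset of $X$, then $|mD|$ is birational on $Y_V$, and so $(mD)^{k+2}\cdot Y_V\geq1$. By \eqref{compare},
$$A^k\cdot V\geq2^{-k-1}m^{-k-2}\geq(4m^3)^{-k}.$$
Now let $e_j=e_j(X,A)$. For rational $t$ with $e_k<t<e_{k-1}$, Lemma \ref{center}(1) gives such a $V$ with $A^k\cdot V\leq(k^2/(e_{k-1}-t))^k$. It follows that $e_{k-1}-e_k\leq4k^2m^3$ for each $k$. Thus $e_0\leq4n^3m^3$.

Since $\ell A-K_X=(\ell-1)A+L_2$, Lemma \ref{nadel} shows that $|\ell A|$ is birational for every integer $\ell\geq\ell_0:=8n^3m^3+2$. We have
$$\ell_0\leq10n^3\,2^{324\cdot2^n}/\eps^3\leq2^{512\cdot2^n}/\eps^3=M.$$
This proves (1). Since $|\ell_0A|$ is birational, $\vol(\ell_0A)\geq1$, which proves (2).
\end{proof}

\subsection{Canonical Calabi-Yau and Terminal Fano Varieties}

\begin{proof}[Proof of Theorem \ref{sharp}]
Theorem \ref{main} with $\eps=1$ gives the lower bound $2^{-n2^{n+9}}$ in (1) and (3), and the upper bound in (2). The lower bound in (2) is \cite[Theorem 3.5(2)]{ETW}, which gives an ample Weil divisor on a canonical Calabi-Yau $n$-fold with $H^0(X,\ell A)=0$ for $1\leq\ell<2^{2^{n-1}}$.

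It remains to compare with $V_n$. We have $s_2-2=5$ and $s_{n+1}-2\geq(s_n-2)^2$. So $s_n-2\geq2^{2^{n-1}}$ for $n\geq2$, and
$$V_n\leq(s_n-2)^{-(2n-1)}\leq2^{-(2n-1)2^{n-1}}.$$
Thus $V_n\leq2^{-n2^{n-1}}$ for $n\geq2$, and $V_{n-1}\leq2^{-n2^{n-2}}$ for $n\geq3$. Raising these inequalities to the powers $2^{10}$ and $2^{11}$ finishes the proof.
\end{proof}

The volumes $V_n$ and $V_{n-1}$ are attained \cite[Propositions 3.1 and 3.6]{ETW}. So in both classes the infimum of the volumes is $2^{-\Theta(n2^n)}$.

\section{Varieties of General Type}

The smooth $n$-folds of general type in \cite[Theorem 1.1]{ETW} have volume roughly $2^{-2^{n/2}}$. Totaro and Wang reached the exponent $2^n$ with klt singularities (see \cite[Introduction]{ETW}). A variant of the Fermat hypersurfaces in \cite{ETW} reaches it with singularities as close to canonical as one likes. So Theorem \ref{main} has the optimal order here too, for every $\eps<1$.

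\begin{theorem}\label{gentype}
Fix $0<\eps<1$. Let $v_n(\eps)$ be the infimum of $\vol(K_X)$ over $\eps$-lc projective $n$-folds with $K_X$ ample. There is a constant $c(\eps)>0$ such that, for all large $n$,
$$2^{-n2^{n+10}}\leq v_n(\eps)\leq2^{-c(\eps)\,n2^n}.$$
\end{theorem}

\begin{proof}
The lower bound is Theorem \ref{main} with $A=K_X$. For the upper bound, choose an integer $q\geq2$ with $q/(q+1)\geq\eps$. For $n>q$, put $p=n-q+2$ and $d=(q+1)(s_p-1)$. Let $X$ be the hypersurface
$$x_0^{s_0}+\cdots+x_{p-1}^{s_{p-1}}+y_1^d+\cdots+y_q^d=0$$
in $\PP(d/s_0,\ldots,d/s_{p-1},1,\ldots,1)$. It has dimension $n$. Its affine cone is smooth away from the origin, and nontrivial stabilizers occur only where all $y_i$ vanish, hence in codimension at least $2$. Since $\sum_{i<p}1/s_i=1-1/(s_p-1)$, the weights add up to $d-1$. So $K_X=\OO_X(1)$, and
$$\vol(K_X)=\frac{s_p-1}{d^{p-1}}\leq(s_p-1)^{-(n-q)}\leq2^{-(n-q)2^{n-q+1}}.$$

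A nontrivial element of a stabilizer has the form $\exp(2\pi ij/d)$ with $0<j<d$. It fixes the equation, so its age on the tangent space of the orbifold $X$ is
$$\alpha=\sum_{l<p}\{j/s_l\}+qj/d,$$
where braces denote fractional parts. This number is positive and congruent to $-j/d$ modulo $1$. Therefore $\alpha\geq\max(1-j/d,\;qj/d)\geq q/(q+1)$. For a quotient by a cyclic group acting freely in codimension one, every log discrepancy is at least the minimum of $1$ and the ages of the nontrivial elements \cite[Section 4]{Reid}. So $X$ is $\eps$-lc.
\end{proof}

Consequently, any lower bound of the form $2^{-o(n2^n)}$ for smooth varieties of general type would have to use the exact threshold $\eps=1$.

\begin{thebibliography}{99}

\bibitem{AI} F.~Ambro and A.~Ito, Successive minima of line bundles, \emph{Adv. Math.} \textbf{365} (2020). arXiv:1901.09341.

\bibitem{AS} U.~Angehrn and Y.-T.~Siu, Effective freeness and point separation for adjoint bundles, \emph{Invent. Math.} \textbf{122} (1995), 291--308.

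\bibitem{Averkov} G.~Averkov, On the size of lattice simplices with a single interior lattice point, \emph{SIAM J. Discrete Math.} \textbf{26} (2012), 515--526.

\bibitem{Bie} P.~Bie, Sharp volume bounds in Picard rank one and polynomial bounds for log Calabi-Yau surfaces. arXiv:2609.23763.

\bibitem{BDY} P.~Bie, P.~Du, and Z.~Yu, Sharp polynomial upper bounds for anticanonical volumes. arXiv:2610.10537.

\bibitem{Birkarcomp} C.~Birkar, Anti-pluricanonical systems on Fano varieties, \emph{Ann. of Math.} \textbf{190} (2019), 345--463.

\bibitem{Birkar} C.~Birkar, Geometry of polarised varieties, \emph{Publ. Math. IH\'ES} \textbf{137} (2023), 47--105.

\bibitem{CC} J.~A.~Chen and M.~Chen, An optimal boundedness on weak $\Q$-Fano 3-folds, \emph{Adv. Math.} \textbf{219} (2008), 2086--2104.

\bibitem{ETW} L.~Esser, B.~Totaro, and C.~Wang, Varieties of general type with doubly exponential asymptotics. arXiv:2109.13383.

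\bibitem{FH} O.~Fujino and K.~Hashizume, Adjunction and inversion of adjunction. arXiv:2105.14531.

\bibitem{GH} P.~Griffiths and J.~Harris, Algebraic geometry and local differential geometry, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{12} (1979), 355--452.

\bibitem{Hensley} D.~Hensley, Lattice vertex polytopes with interior lattice points, \emph{Pacific J. Math.} \textbf{105} (1983), 183--191.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Liu} H.~Liu, On Fano indices of weighted projective spaces. arXiv:2608.03434.

\bibitem{MN} M.~Musta\c{t}\u{a} and J.~Nicaise, Weight functions on non-Archimedean analytic spaces and the Kontsevich-Soibelman skeleton, \emph{Algebr. Geom.} \textbf{2} (2015), 365--404.

\bibitem{Reid} M.~Reid, Young person's guide to canonical singularities, in \emph{Algebraic geometry, Bowdoin 1985}, Amer. Math. Soc., 1987, 345--414.

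\bibitem{SU} I.~Shestakov and U.~Umirbaev, Poisson brackets and two-generated subalgebras of rings of polynomials, \emph{J. Amer. Math. Soc.} \textbf{17} (2004), 181--196.

\bibitem{Zhu} M.~Zhu, On explicit birational geometry for polarised varieties. arXiv:2303.12292.

\end{thebibliography}

\end{document}
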